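\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\blacklozenge$\par\bigskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\re}{{\restriction}}

\begin{document}
\title{How to seal the universally Baire sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}

\noindent
Woodin showed that Sealing can be forced if there are a supercompact
cardinal and a proper class of Woodin cardinals. We replace the supercompact
by a strong cardinal reflecting a proper class of strong cardinals, as
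suggested by M\"uller and Sargsyan. No iterability hypothesis is used.
In particular, if $\delta$ is a Woodin limit of Woodin cardinals, then
Sealing holds in a L\'evy collapse of $V_\delta$.

\section{Introduction}

Generic absoluteness theorems say that large cardinals fix the theory of
some definable inner model. A proper class of Woodin cardinals does this for
$L(A,\R)$, whenever $A$ is universally Baire. Woodin's principle
{\em Sealing\/} (defined in \S2) asserts the same of $L(\Gamma^\infty,\R)$,
where $\Gamma^\infty$ is the collection of all universally Baire sets.
Sealing fails in the usual canonical inner models, so the first thing to ask
is which large cardinals allow it to be forced.

Two kinds of theorem are known. Woodin forced Sealing from a supercompact
cardinal and a proper class of Woodin cardinals \cite{Larson}, and M\"uller
and Sargsyan \cite{MuSa} gave a second proof from the same hypothesis.
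Sargsyan and Trang \cite{Exact,Iterability,Partial} forced it over hod mice,
and more generally over universes that know how to iterate themselves. Using
descriptive inner model theory they concluded that Sealing is consistent
relative to a Woodin limit of Woodin cardinals. This left open whether a
large cardinal axiom weaker than supercompactness is enough to force Sealing
over an arbitrary universe. M\"uller and Sargsyan raised the problem in
\cite{MuSa}, and proposed a strong cardinal reflecting the strong cardinals
as the right hypothesis.

We show that their hypothesis suffices. Our first result, proved in \S4,
concerns a countable hull of a rank of $V$ and its iterates. It says that
what the derived model of such an iterate thinks of a universally Baire set
depends only on the set, and not on the iterate.

The second result is stated in \S5 and proved in \S\S6 and 7.
{\em Suppose there are proper classes of Woodin cardinals and of strong
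cardinals, and $\kappa$ is a strong cardinal reflecting the strong cardinals.
Then there is a cardinal $\theta$ such that Sealing holds in every generic
extension in which $\theta$ is countable.} It follows that Sealing can be
forced over $V_\delta$ whenever $\delta$ is a Woodin limit of Woodin
cardinals. In Woodin's setting it follows that the supercompact need not be
collapsed, since some smaller cardinal will do. Our hypothesis is much
weaker than a Woodin limit of Woodin cardinals, so we also improve the upper
bound of Sargsyan and Trang in terms of traditional large cardinals. (Their
exact equiconsistency, which is in terms of hybrid mice, is of course not
affected.)

There is one respect in which the result falls short of what is asked in
\cite{MuSa}, where the specific value $\theta=2^{2^\kappa}$ is proposed. We
obtain this, and indeed $\theta<\kappa$, for every $\kappa$ as above except
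the least one. For the least one, collapsing $2^\kappa$ gives the first of
the two clauses of Sealing, but our proof of the second may require a larger
collapse.

The reader should know the basic facts on homogeneously Suslin sets and
derived models, as found in \cite{DMT}. Iteration trees enter only through
Fact C of \S3. Fine structure plays no role.

\section{Sealing and iteration games}

By an {\em extension\/} we always mean a set generic extension, possibly
trivial. {\em Sealing\/} is the conjunction of the following statements.
\begin{enumerate}
\item[(S1)] In every extension, $L(\Gamma^\infty,\R)\models\AD^+$ and every
set of reals in $L(\Gamma^\infty,\R)$ is universally Baire.
\item[(S2)] For all extensions $V[G]\subseteq V[G']$ there is an elementary
embedding of $L(\Gamma^\infty,\R)^{V[G]}$ into $L(\Gamma^\infty,\R)^{V[G']}$
which sends each universally Baire set to its canonical extension.
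\end{enumerate}

\noindent{\bf Woodin's Sealing Theorem} (see \cite[Theorem 3.4.17]{Larson}
and \cite{MuSa}){\bf :} {\em If there is a proper class of Woodin cardinals
and $\kappa$ is supercompact, then $\Col(\omega,2^\kappa)$ forces Sealing.}

\medskip

A cardinal $\kappa$ is {\em strong reflecting strongs\/} if for every
$\lambda>\kappa$ there is $j:V\to M$ with critical point $\kappa$ such that
$j(\kappa)>\lambda$, $V_\lambda\subseteq M$, and $V$ and $M$ have the same
strong cardinals below $\lambda$. If $\delta$ is Woodin, then $V_\delta$ has
a proper class of such cardinals.

\medskip

\noindent{\bf Question 1.32 of \cite{MuSa}:} {\em Assume proper classes of
Woodin cardinals and of strong cardinals, and let $\kappa$ be strong
reflecting strongs. Does $\Col(\omega,2^{2^\kappa})$ force Sealing?}

\medskip

The proofs in \cite{Iterability} and \cite{MuSa} represent
$L(\Gamma^\infty,\R)^{V[G]}$ as the derived model of an iterate of $V$. They
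alternate genericity iterations with ultrapowers by extenders on $\kappa$
and its images, and we shall do the same. Their iteration is built in an
extension of $V$, so something has to keep it going there. In
\cite{Iterability} this is an iterability hypothesis. In \cite{MuSa} it is
supercompactness, which provides target models that remain countably closed
after the collapse.

We iterate a countable hull instead, and we do it in $V$. Genericity
iterations are then moves in the weak iteration game, and by the theorem of
Martin and Steel \cite{Trees} their last models can be embedded back into the
universe. The extenders on $\kappa$ are another matter. They overlap the
Woodin cardinals that have been used, and are applied to models other than
the one they come from. This is the move that Andretta and Steel
\cite[\S\S2, 4]{AS} call {\em going back}, and arbitrary embeddings into $V$
do not agree well enough to survive it. Their remedy is to embed the iterates
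into an auxiliary background universe. A move that goes back is answered by
copying it there, and after each such move one passes to a new background.

Our construction resembles theirs. The backgrounds of \cite{AS} are hulls of size
$2^{\aleph_0}$. As we only go back to one critical point, we can use
ultrapowers of $V$ instead, and dispense with the supports of \cite{AS}.
Countable closure in $V$ is all that is required of these ultrapowers, and
this is why supercompactness disappears. We also use the method of
\cite{Free} for moving homogeneity systems along embeddings into the
background.

The price is that the iteration no longer produces
$L(\Gamma^\infty,\R)^{V[G]}$. What it produces is a first order fact about
the hull, and hence about $V$: the theory of a certain derived model
condenses to countable substructures. It follows that $\Gamma^\infty$ is
closed under definability in that model. The prototype here is Woodin's
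theorem that complete $(\Sigma^2_1)^{\mathrm{uB}}$ sets become universally
Baire after a collapse above a strong cardinal (see \cite{DMT,Wilson}). We do
not show that $L(\Gamma^\infty,\R)$ embeds into the derived model. It embeds
into a Wadge initial segment of it, and that turns out to be enough.

\medskip

\noindent{\bf Open problem:} Does Question 1.32 of \cite{MuSa} have a
positive answer for the least cardinal that is strong reflecting strongs?

\section{Preliminaries}

From now on {\em we assume that there is a proper class of Woodin cardinals}.
Talk of extensions of $V$ abbreviates statements about forcing. A
{\em model\/} is a transitive model of a large enough finite part of ZFC. We
use freely that if $N[g]\subseteq N[g']$ are extensions of $N$, with
$g'\subseteq\mathbb{P}$, then $N[g']$ is an extension of $N[g]$ by a poset of
size at most $2^{|\mathbb{P}|}$.

A set $A\subseteq\R=\omega^\omega$ is {\em $\gamma$-uB\/} if $A=p[T]$ for
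some trees $T,U$ that project to complements in every extension by a poset
of size $<\gamma$. The {\em canonical extension\/} of $A$ is $p[T]$ as
computed there. It does not depend on the trees, and we sometimes denote it
by $A$ again. The set $A$ is {\em universally Baire\/} (uB) if it is
$\gamma$-uB for all $\gamma$, and then so are its canonical extensions. We
write $\Gamma^N$ for the collection of uB sets of a model $N$. Being uB is a
$\Pi_2$ property, so we have:
\begin{quote}
$(*)$\quad If $\nu$ is strong and $G$ is generic for a poset in $V_\nu$, then
a set is uB in $V[G]$ iff it is $\gamma$-uB there for all $\gamma<\nu$, iff
it is uB in $V_\nu[G]$.
\end{quote}

A {\em tower\/} is a sequence $\langle\mu_n\mid n<\omega\rangle$ of countably
complete ultrafilters, $\mu_n$ on $\zeta^n$ for a fixed ordinal $\zeta$, with
$\mu_{n+1}$ projecting to $\mu_n$. It is {\em wellfounded\/} if every
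sequence of sets $Y_n\in\mu_n$ has a {\em thread}, that is, a $z$ with
$z\re n\in Y_n$ for all $n$. Equivalently, the direct limit of the
ultrapowers is wellfounded. Equivalently again, there are no
{\em descending functions}: ordinal valued $f_n$ with
$f_{n+1}(u)<f_n(u\re n)$ for $\mu_{n+1}$-almost all $u$. A {\em system\/} is
a family $\mu=\langle\mu_s\mid s\in\omega^{<\omega}\rangle$ such that
$\mu_x=\langle\mu_{x\re n}\mid n<\omega\rangle$ is a tower for each real $x$.
We let
$$S(\mu)=\{x\mid\mu_x\mbox{ is wellfounded}\}.$$
In an extension by a poset of size $<\gamma$, every $\gamma$-complete measure
is generated by one of the ground model, and {\em we identify the two}. Thus,
if $\pi$ is defined on the ground model, the pointwise image $\pi\mu$ of a
$\gamma$-complete tower or system of the extension makes sense.

We shall need four known facts.

\medskip

\noindent{\bf Fact A} (Martin--Solovay, Martin--Steel, Woodin; see
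\cite{DMT}){\bf :} {\em If $\mu$ is a $\gamma$-complete system, then $S(\mu)$
is $\gamma$-uB, and in an extension by a poset of size $<\gamma$ its
canonical extension is $S(\mu)$ as computed there. Given a proper class of
Woodin cardinals, every uB set is of the form $S(\mu)$ with $\mu$ as complete
as we wish.}

\medskip

\noindent{\bf Fact B} (see \cite{FMW,DMT}){\bf :} {\em Let $C\subseteq\R$,
let $\dot C$ be a $\Col(\omega,\gamma)$-name for a set of reals, and let
$V_\zeta$ be a model containing $\dot C$ and $\gamma$. Suppose that for club
many countable $Y\prec V_\zeta$, with uncollapse $\sigma:\bar V\to Y$, and
all $h\subseteq\Col(\omega,\sigma^{-1}(\gamma))$ generic over $\bar V$, we
have $\sigma^{-1}(\dot C)^h=C\cap\bar V[h]$. Then $C$ is $\gamma$-uB.}

\medskip

\noindent[The two trees search for such $Y$ and $h$ with $x\in\bar V[h]$, and
with $x$ inside, respectively outside, $\sigma^{-1}(\dot C)^h$.]

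The next fact combines Neeman's genericity iteration of length $\omega$
\cite[\S7]{Neeman} with the existence of realizable branches
\cite[Theorem 4.3]{Trees}. It is used in this way in \cite{Free}.

\medskip

\noindent{\bf Fact C:} {\em Let $N$ be a countable model and $\pi:N\to V_\eta$
elementary. Let $\delta$ be Woodin in $N$ with $\cf(\eta)>\pi(\delta)$, let
$\alpha<\delta$, and let $y$ be hereditarily countable. Then there are a
countable model $N^+$ and elementary maps $l:N\to N^+$ and
$\pi^+:N^+\to V_\eta$ such that
\begin{enumerate}
\item $\pi^+\circ l=\pi$ and $l$ is the identity on $V^N_{\alpha+1}$;
\item every element of $N^+$ is $l(f)(a)$ for some $f\in N$ and
$a\in l(V^N_\delta)$;
\item $y\in N^+[h]$ for some $h\subseteq\Col(\omega,l(\delta))$ generic over
$N^+$.
\end{enumerate}}

For a collection $\Delta$ of sets of reals, $L(\Delta)$ is the least inner
model with $\Delta$ as an element. In all our cases its reals are
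$\bigcup\Delta$. As all sharps exist, $L(\Delta)$ has a class of Silver
indiscernibles over $\{\Delta\}\cup\Delta\cup\bigcup\Delta$. This class
contains all large enough cardinals, and every element of $L(\Delta)$ is
definable from indiscernibles and members of that set. For a finite sequence
$\vec a$ from $\Delta\cup\bigcup\Delta$, let $\Th(\Delta;\vec a)$ be the set
of formulas $\varphi$ such that
$L(\Delta)\models\varphi(\Delta,\vec a,c_1,\ldots,c_n)$ for indiscernibles
$c_1<\cdots<c_n$.

Let $\kappa$ be an inaccessible limit of Woodin cardinals, let $g$ be generic
for a poset in $V_\kappa$, and let $K\subseteq\Col(\omega,{<}\kappa)$ be
generic over $V[g]$. Let $\R^*$ be the set of reals of $V[g][K]$. If $A$ is
uB in some $V_\kappa[g][K\re\alpha]$, $\alpha<\kappa$, let
$A^*\subseteq\R^*$ be the union of its canonical extensions to the later
stages. Let $\Hom^*$ be the collection of all these $A^*$. Then $L(\Hom^*)$
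is a {\em derived model\/} of $V[g]$ at $\kappa$.

\medskip

\noindent{\bf Fact D} (Woodin; see \cite{DMT,Free,Larson}){\bf :}
{\em
\begin{enumerate}
\item $L(\Hom^*)$ satisfies $\AD^+$ and its reals are $\R^*$.
\item It is also a derived model of each extension $V[g']\subseteq V[g]$,
with the same $\Hom^*$ and the same operation $A\mapsto A^*$.
\item Suppose $\kappa$ is an inaccessible limit of Woodins in a countable
model $N$, and $N[g_0]\subseteq N[g_1]\subseteq\cdots$ are extensions by
posets in $V^N_\kappa$ such that each $\alpha<\kappa$ is countable in one of
them. Then $N[g_0]$ has a derived model at $\kappa$ with
$\R^*=\bigcup_n\R^{N[g_n]}$ and
$\Hom^*=\{A^*\mid\exists n\,(A\in\Gamma^{V_\kappa^N[g_n]})\}$, where $A^*$ is
the union of the canonical extensions of $A$ to the later $N[g_m]$.
\end{enumerate}}

We also use that $\AD^+$ passes to inner models with the same reals
\cite{AD+}.

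\begin{definition}
\rm A {\em parameter\/} of a model is one of its reals or uB sets. Put $x^*=x$
for reals $x$. The {\em type\/} of a finite sequence $\vec a$ of parameters
of $V_\kappa[g]$ is $\Th(\Hom^*;\vec a^{\,*})$. Let $t\subseteq V_\kappa$ be
the set of all $(\mathbb{P},p,\dot a,\varphi)\in V_\kappa$ such that $p$
forces that $\dot a$ is a sequence of parameters whose type contains
$\varphi$.

If $(R,T)$ is transitive and elementarily equivalent to $(V_\kappa,t)$, and
$g\subseteq\mathbb{P}\in R$ is generic over $R$, let
$$T[g](\vec a)=\{\varphi\mid(\mathbb{P},p,\dot a,\varphi)\in T
\mbox{ for some $p\in g$ and some $\dot a$ with }\dot a^g=\vec a\}.$$
\end{definition}

By homogeneity the type does not depend on $K$, and it is equal to
$t[g](\vec a)$. By Fact D(2) it does not change when we enlarge $V[g]$ and
replace $\vec a$ by its canonical extension.

The following lemma is well known; compare \cite{Free}.

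\begin{lemma}
\label{towers}
Let $\pi:N\to N'$ be an elementary map of models and let $\gamma$ be
inaccessible in $N$. Let $N[g]$ and $N'[g']$ be extensions by posets of size
$<\gamma$ and $<\pi(\gamma)$ respectively. Suppose $\vec\mu\in N[g]$ is a
$\gamma$-complete tower and $\pi\vec\mu\in N'[g']$. Then $\vec\mu$ is
wellfounded in $N[g]$ iff $\pi\vec\mu$ is wellfounded in $N'[g']$.
\end{lemma}

\begin{proof}
As the forcings are small, descending functions can always be chosen so that
each of them is in the ground model. If $f_n\in N$ are descending for
$\vec\mu$, then the $\pi(f_n)$ are descending for $\pi\vec\mu$. By
absoluteness $N'[g']$ sees that the direct limit is illfounded.

Now suppose $\vec\mu$ is wellfounded. Cover it by a set $\Sigma\in N$ of
fewer than $\gamma$ measures, all $\gamma$-complete. In $N$ there are fewer
than $\gamma$ towers from $\Sigma$. Choose a sequence without a thread for
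each illfounded one, and intersect. This gives
$\langle Y_\nu\mid\nu\in\Sigma\rangle\in N$, with $Y_\nu\in\nu$, such that in
$N$ no tower from $\Sigma$ has both descending functions and a thread through
the $Y$'s. The same holds in $N'$ of $\pi(\Sigma)$ and $\pi(Y)$. For each
bound on the values of the functions, this statement says that a certain tree
of $N'$ is wellfounded. It therefore applies to towers and threads outside
$N'$ as well. But $\vec\mu$ has a thread $z$ through the $Y$'s, and
$\pi\circ z$ is a thread for $\pi\vec\mu$.
\end{proof}

\section{Going back}

In this section $\kappa$ is a measurable limit of Woodin cardinals, and $t$
is as in \S3.

\begin{definition}
\rm A {\em background\/} is an elementary embedding $j:V\to W$ with critical
point $\kappa$ such that $W$ is transitive, $W$ is closed under
$\omega$-sequences, and
$W=\{j(f)(a)\mid f:V_\kappa\to V,\ a\in j(V_\kappa)\}$.
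\end{definition}

A background is the ultrapower map of an extender, and so is coded by a set.
If $j:V\to W$ and $j':V\to W'$ are backgrounds, then $j(j'):W\to j(W')$ is a
background in the sense of $W$, with critical point $j(\kappa)$. The map
$j(j')\circ j=j\circ j'$ is again a background.

\begin{lemma}
\label{linear}
Let $j_n:V\to W_n$ be backgrounds with $j_{n+1}=k_n\circ j_n$, where $k_n$ is
a background of $W_n$ at $j_n(\kappa)$. Then the direct limit of the $W_n$ is
wellfounded.
\end{lemma}

\begin{proof}
This is the usual argument for linear iterations. Let $\alpha$ be least such
that some such sequence sends $\alpha$ into the illfounded part of its limit.
Then for some $n$ an ordinal $\beta<j_n(\alpha)$ of $W_n$ is sent there too.
By countable closure $W_n$ contains the tail of the sequence and a witness to
illfoundedness below the image of $\beta$. This contradicts the minimality of
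$j_n(\alpha)$ in $W_n$.
\end{proof}

Fix $\eta$ with $\cf(\eta)>\kappa$ and $V_\eta\prec_{\Sigma_m}V$ for a large
$m$. Fix a countable model $\bar N$ and an elementary
$\bar\pi:\bar N\to V_\eta$ with $\bar\pi(\bar\kappa,\bar t)=(\kappa,t)$.

\begin{definition}
\rm A {\em position\/} is a quadruple $p=(N,i,j,\pi)$, where $N$ is a countable
model, $i:\bar N\to N$ is elementary with critical point $\bar\kappa$,
$j:V\to W$ is a background, $\pi:N\to j(V_\eta)$ is elementary, and
\begin{enumerate}
\item $\pi\circ i=j\circ\bar\pi$;
\item $V^N_{\bar\kappa+1}=V^{\bar N}_{\bar\kappa+1}$, and $\pi$ agrees with
$\bar\pi$ on this set;
\item $N=\{i(f)(a)\mid f\in\bar N,\ \mathrm{dom}(f)=V^{\bar N}_{\bar\kappa},\
a\in R_N\}$.
\end{enumerate}
Here $\kappa_N=i(\bar\kappa)$, $R_N=V^N_{\kappa_N}$ and $t_N=i(\bar t)$. A
{\em stage\/} is a pair $(p,g)$ with $g$ generic over $N$ for a poset in
$R_N$.
\end{definition}

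\noindent{\bf Remarks.}
\begin{enumerate}
\item Clause (2) is the agreement needed for going back. It could not hold
for a map into $V_\eta$ commuting with $\bar\pi$, since such a map sends
$\kappa_N$ to $\kappa$.
\item As $W$ is countably closed, Fact C can be applied to $\pi$ inside $W$.
If this is done with $\bar\kappa<\alpha<\delta<\kappa_N$, then
$(N^+,l\circ i,j,\pi^+)$ is again a position.
\end{enumerate}

The next lemma is the move that goes back. The model $P$ is the ultrapower of
$N'$ by the extender of $i$, and $\rho$ is the copy map.

\begin{lemma}
\label{back}
Let $(N,i,j,\pi)$ and $(N',i',j',\pi')$ be positions. There are a position
$(P,i^*,j\circ j',\rho)$ and elementary maps $e:N\to P$ and $e':N'\to P$ such
that
\begin{enumerate}
\item $i^*=e\circ i=e'\circ i'$;
\item $\rho\circ e=j(j')\circ\pi$ and $\rho\circ e'=j\circ\pi'$;
\item $V^P_{\kappa_N}=R_N$, $e$ is the identity on $R_N$, and
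$e'(\bar\kappa)=\kappa_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U=V^{\bar N}_{\bar\kappa}$, so that $\pi'(U)=V_\kappa$. Let
$$H=\{j(\pi'(f))(\pi(a))\mid f\in N',\ \mathrm{dom}(f)=U,\ a\in R_N\}.$$
Since $\cf(\eta)>\kappa$, the model $N'$ contains Skolem functions with
domain $U$ for all formulas. Hence $H\prec j(j'(V_\eta))$. Let $\rho:P\to H$
be the uncollapse.

Constant functions show that $\ran(j\circ\pi')\subseteq H$. As $j(j')$ is the
identity on $j(V_\kappa)$, for $f\in\bar N$ and $a\in R_N$ we have
$$j(j')\big(\pi(i(f)(a))\big)=j\big(j'(\bar\pi(f))\big)(\pi(a))
=j\big(\pi'(i'(f)\re U)\big)(\pi(a)).$$
So $\ran(j(j')\circ\pi)\subseteq H$ as well. We can therefore define $e$ and
$e'$ by (2). Both $\rho\circ e\circ i$ and $\rho\circ e'\circ i'$ equal
$j\circ j'\circ\bar\pi$. This gives (1), and clause (1) of the definition of
position.

We claim that $H\cap j(V_\kappa)=\pi[R_N]$. The identity function gives one
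inclusion. For the other, suppose $j(\pi'(f))(\pi(a))\in j(V_\kappa)$. We may
assume that $f$ maps $U$ into $U$. By clause (2) for $N'$, we have
$f\in\bar N$ and $\pi'(f)=\bar\pi(f)$. So the element in question is
$\pi(i(f)(a))$, which proves the claim.

Now $j(V_\kappa)$ is a rank initial segment of $j(j'(V_\eta))$, and
$j(\kappa)=j(\pi'(\bar\kappa))$. So the claim gives (3), and shows that
$\rho$ agrees with $\pi$ on $R_N$. In particular $P$ satisfies clause (2).
Finally, each element of $P$ is $e'(f)(a)$ with $a\in R_N$, and
$f=i'(f_0)(b)$ for some $b\in R_{N'}$. The element is then
$i^*(f_0)(e'(b))(a)$, and clause (3) follows by pairing $e'(b)$ with $a$.
\end{proof}

To compare the uB sets of different stages we turn them into sets of reals
of $V$.

\begin{definition}
\rm Let $R$ be a model of ZFC with a proper class of Woodin cardinals, and let
$g\subseteq\mathbb{P}\in R$ be generic over $R$. A {\em code\/} over $R[g]$
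for $A\in\Gamma^{R[g]}$ is a system $\mu\in R[g]$ with $S(\mu)^{R[g]}=A$ and
the following property. In $R$ there are a Woodin $\delta$ and an
inaccessible $\gamma>\delta$ such that $\mathbb{P}\in V^R_\delta$ and $\mu$
is $\gamma$-complete.

If $(p,g)$ is a stage and $\mu$ is a code over $R_N[g]$ for $A$, let
$A^\pi=S(\pi\mu)$, as computed in $W$. For a real $x$ let $x^\pi=x$.
\end{definition}

Note that $\pi\mu\in W$. By countable closure the existence of threads is
absolute between $W$ and $V$. So $S(\pi\mu)$ depends only on the family
$\pi\mu$, and not on $W$.

\begin{lemma}
\label{interpret}
$A^\pi$ does not depend on the code. If $R_N[g]\subseteq R_N[g']$ and $A'$ is
the canonical extension of $A$ to $R_N[g']$, then $(A')^\pi=A^\pi$ and
$A'=A^\pi\cap R_N[g']$.
\end{lemma}

\begin{proof}
Let $\mu$ and $\nu$ be codes for $A$, and let $x$ be any real. Choose
$\delta<\gamma$ that work for both codes. Apply Fact C in $W$ to $\delta$, to
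some $\alpha<\delta$ above the rank of the power set of the poset, and to
$y=(g,x)$. Then $l$ lifts to an elementary map from $N[g]$ to $N^+[g]$, so
$S(l\mu)=S(l\nu)$ holds in $N^+[g]$. By Fact A it holds in $N^+[h]$, which is
an extension of $N^+[g]$ by a poset of size $<l(\gamma)$. Lemma \ref{towers},
applied to $\pi^+$, now shows that $x\in S(\pi\mu)$ iff $x\in S(\pi\nu)$.

A sufficiently complete code for $A$ is also a code for $A'$. This and Lemma
\ref{towers} give the second statement.
\end{proof}

Let ${\cal A}(p,g)$ be the set of all $a^\pi$, for $a$ a parameter of
$R_N[g]$.

\begin{definition}
\rm A stage $(p_1,g_1)$, with $p_1=(N_1,i_1,j_1,\pi_1)$, {\em continues\/} the
stage $(p,g)$ if there are an elementary $d:N\to N_1$ and a background $k$ of
$W$ at $j(\kappa)$ such that
\begin{enumerate}
\item $i_1=d\circ i$, $j_1=k\circ j$ and $\pi_1\circ d=k\circ\pi$;
\item $R_N$ is a rank initial segment of $N_1$, and $d$ is the identity on it;
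\item $g\in N_1[g_1]$, and $\kappa_N$ is countable in $N_1[g_1]$.
\end{enumerate}
\end{definition}

In this situation $g$ is generic over $N_1$ and $R_N[g]\prec R_{N_1}[g]$.
These two models have the same parameters, and codes over the first are codes
over the second. Moreover $\pi_1$ agrees with $\pi$ on $R_N$. Hence
$a^{\pi_1}=a^\pi$ for every parameter $a$ of $R_N[g]$.

\begin{lemma}
\label{absorb}
For any stages $(p,g)$ and $(p',g')$ there is a stage $(p_1,g_1)$ continuing
$(p,g)$ with ${\cal A}(p',g')\subseteq{\cal A}(p_1,g_1)$.
\end{lemma}

\begin{proof}
Write $R'=R_{N'}$. In $R'$ choose $\bar\kappa<\beta<\delta<\delta_1<\gamma$
such that
\begin{itemize}
\item $\beta$ is inaccessible and the poset of $g'$ has rank $<\beta$;
\item $\delta$ and $\delta_1$ are Woodin;
\item $\gamma$ is inaccessible, and $\Col(\omega,\delta)$ forces over $R'$
that all $\gamma$-uB sets are uB.
\end{itemize}
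For each $B\in\Gamma^{R'[g']}$ fix a $\gamma$-complete code $\nu_B$. Write
$\nu_B=s_B\circ r_B$, where $s_B\in R'$ is a function with domain $\beta$ and
$r_B:\omega^{<\omega}\to\beta$.

Let $P,\rho,e,e'$ be given by Lemma \ref{back}. Then $e'(\beta)>\kappa_N$.
Apply Fact C to $\rho$, inside its background, with the Woodin cardinal
$e'(\delta)$, with $\alpha=e'(\beta)$, and with
$$y=\big(g,\ \R^{R'[g']},\ \{e'\circ r_B\mid B\in\Gamma^{R'[g']}\}\big).$$
We get $l:P\to N_1$, a position $p_1=(N_1,l\circ i^*,j\circ j',\pi_1)$, and a
generic $g_1\subseteq\Col(\omega,le'(\delta))$ with $y\in N_1[g_1]$. The maps
$d=l\circ e$ and $k=j(j')$ show that $(p_1,g_1)$ continues $(p,g)$. The reals
of $R'[g']$ are in ${\cal A}(p_1,g_1)$.

Fix $B$. As $l$ is the identity on $e'(\beta)$, the system
$$\nu=le'\nu_B=le'(s_B)\circ(e'\circ r_B)$$
belongs to $R_{N_1}[g_1]$. It is $le'(\gamma)$-complete. By the choice of
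$\gamma$ and $\delta_1$ it is a code over $R_{N_1}[g_1]$ for some uB set
$B_1$. Since $\pi'\nu_B$ is countable and $j$ fixes every set of reals,
$$B_1^{\pi_1}=S(\rho e'\nu_B)=S(j(\pi'\nu_B))=j(S(\pi'\nu_B))=B^{\pi'}.$$
\end{proof}

\begin{theorem}
\label{invariance}
Let $(p,g)$ and $(p',g')$ be stages. Let $\vec a$ and $\vec b$ be sequences
of parameters of $R_N[g]$ and $R_{N'}[g']$ with
$\vec a^{\,\pi}=\vec b^{\,\pi'}$. Then
$t_N[g](\vec a)=t_{N'}[g'](\vec b)$.
\end{theorem}

\begin{proof}
Start from the given stages and use Lemma \ref{absorb} on both sides. We get
sequences $(p_n,g_n)$ and $(p'_n,g'_n)$, in which each stage continues the
preceding one, such that
$${\cal A}(p'_n,g'_n)\subseteq{\cal A}(p_{n+1},g_{n+1})\quad\mbox{and}\quad
{\cal A}(p_n,g_n)\subseteq{\cal A}(p'_{n+1},g'_{n+1}).$$
Let ${\cal A}=\bigcup_n{\cal A}(p_n,g_n)=\bigcup_n{\cal A}(p'_n,g'_n)$. Let
$\R^*$ be the set of reals in $\cal A$, and let $\Delta$ be the collection of
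all $C\cap\R^*$, for $C$ a set of reals in $\cal A$. Let $\vec u$ be the
result of intersecting with $\R^*$ each set that occurs in $\vec a^{\,\pi}$.
By symmetry it suffices to show that
$$t_N[g](\vec a)=\Th(\Delta;\vec u).$$

Let $N_\omega$ be the direct limit of the $N_n$. The maps $\pi_n$ induce an
elementary embedding of $N_\omega$ into a rank initial segment of the direct
limit $W_\omega$ of the backgrounds. By Lemma \ref{linear} we may take
$W_\omega$ and $N_\omega$ to be transitive. Let $\kappa_\omega$, $R_\omega$,
$t_\omega$ be the images of $\kappa_N$, $R_N$, $t_N$ in $N_\omega$. The limit
map on $N_n$ is the identity on $R_{N_n}$. So $R_\omega$ is the union of its
rank initial segments $R_{N_n}$, each $g_n$ is generic over $N_\omega$, and
$R_{N_n}[g_n]\prec R_\omega[g_n]$. These two models have the same parameters.
Also $t_N[g](\vec a)=t_\omega[g](\vec a)$.

Apply Fact D(3) to the models $N_\omega[g_n]$. The resulting derived model of
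$N_\omega[g]$ has $\R^*$ as its set of reals. Let $A$ be uB in
$R_{N_n}[g_n]$ and let $n\leq n'$. By elementarity, the canonical extension
of $A$ to $R_\omega[g_{n'}]$ is its canonical extension to
$R_{N_{n'}}[g_{n'}]$. By Lemma \ref{interpret} this is the restriction of
$A^{\pi_{n'}}=A^{\pi_n}$ to the reals of that model. Thus
$A^*=A^{\pi_n}\cap\R^*$. It follows that $\Hom^*=\Delta$ and
$\vec a^{\,*}=\vec u$.

So $t_\omega[g](\vec a)$ is $\Th(\Delta;\vec u)$ as computed in a collapse
extension $N_\omega[g][K]$. Take a normal measure of $N_\omega$ on a cardinal
above $\kappa_\omega$. Its iterations copy to the inner model $W_\omega$, so
they are all wellfounded. The same is then true of the iterations of the
small extension $N_\omega[g][K]$. Hence that model computes the sharp of
$\Delta$ correctly.
\end{proof}

\section{How to seal}

We first isolate the property of $\kappa$ that the proof uses.

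\begin{definition}
\rm A cardinal $\kappa$ is {\em faithful\/} if for every limit ordinal
$\lambda>\kappa$ there is an elementary $j:V\to M$ with critical point
$\kappa$ such that $j(\kappa)>\lambda$, $V_\lambda\subseteq M$, and
$\Gamma^{V[G]}=\Gamma^{M[G]}$ whenever $G$ is generic for a poset in
$V_\lambda$.
\end{definition}

\noindent{\bf Remarks.}
\begin{enumerate}
\item A faithful cardinal is strong, and hence a limit of Woodin cardinals.
By $(*)$ applied in $M$, we have $\Gamma^{M[G]}=\Gamma^{j(V_\kappa)[G]}$.
\item The embedding can be taken to be a background. Start with a witness $j$
for an inaccessible $\lambda'>\lambda$, and collapse the countably closed
hull $\{j(f)(a)\mid f:V_\kappa\to V,\ a\in V_{\lambda'}\}$. The uncollapse is
the identity on $V_{\lambda'}$, so it lifts to the extensions in question and
fixes their sets of reals.
\end{enumerate}

Call $\lambda$ a {\em closure point\/} if it is a limit of Woodin cardinals
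and, for each poset $\mathbb{P}\in V_\lambda$,
\begin{itemize}
\item for some $\gamma<\lambda$, $\mathbb{P}$ forces that all $\gamma$-uB
sets are uB;
\item for all $\gamma<\lambda$, $\mathbb{P}$ forces that each uB set is
$S(\mu)$ for a $\gamma$-complete system $\mu$ of rank $<\lambda$.
\end{itemize}
By Replacement and Fact A there are arbitrarily large closure points.

\begin{lemma}
\label{examples}
\begin{enumerate}
\item If there is a proper class of strong cardinals and $\kappa$ is strong
reflecting strongs, then $\kappa$ is faithful.
\item Supercompact cardinals are faithful.
\item If $\kappa$ is faithful and $\nu>\kappa$ is strong, then $\kappa$ is
faithful in $V_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $\lambda$, take a strong $\nu>\lambda$ and $j:V\to M$ such that
$j(\kappa)>\nu$, $V_\nu\subseteq M$ and $\nu$ is strong in $M$. By $(*)$,
$\Gamma^{V[G]}=\Gamma^{V_\nu[G]}=\Gamma^{M[G]}$.

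(2) This is a standard step in proofs of Woodin's theorem; see \cite{MuSa}.
We may assume that $\lambda$ is a closure point. Take $j:V\to M$ with
$j(\kappa)>\lambda$ and $M$ closed under sequences of length $|V_\lambda|$.
Let $A$ be uB in $V[G]$. Then $A=S(\mu)$ for a $\gamma$-complete
$\mu\in V_\lambda[G]$, where $\gamma$ is inaccessible and larger than
$\kappa$ and the poset. We have $j\mu\in M[G]$, and $S(j\mu)=A$ there by
Lemma \ref{towers}. So $A$ is $j(\kappa)$-uB in $M[G]$, and is uB there by
$(*)$. Conversely, a uB set of $M[G]$ is $\gamma$-uB in $V[G]$ for all
$\gamma<\lambda$, by the same trees. It is therefore uB in $V[G]$.

(3) Fix $\lambda<\nu$, and a function in $V_\nu$ assigning to each poset in
$V_\lambda$ a name for $\Gamma^{V[G]}$. By $(*)$ these are also names for
$\Gamma^{V_\nu[G]}$. There is a background $j$ with $j(\kappa)>\lambda$ and
$V_\lambda\subseteq j(V_\kappa)$ for which they are names for
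$\Gamma^{j(V_\kappa)[G]}$. This is a $\Sigma_2$ statement, so it holds in
$V_\nu$.
\end{proof}

Say that an extension $V[G]$ is {\em good\/} if $L(\Gamma^{V[G]})$ satisfies
$\AD^+$ and all its sets of reals are in $\Gamma^{V[G]}$. Say that a pair of
extensions $V[G]\subseteq V[G']$ is {\em tight\/} if both are good and
$$\Th(\Gamma^{V[G]};\vec a)=\Th(\Gamma^{V[G']};\vec a\,')$$
for all parameters $\vec a$ of $V[G]$, where $\vec a\,'$ is the canonical
extension of $\vec a$. A tight pair has an embedding as in (S2): send each
parameter to its canonical extension, send the $\alpha$th indiscernible to
the $\alpha$th indiscernible, and extend by definability. Finally, say that
$\theta$ {\em seals\/} if every pair $V[G]\subseteq V[G']$ with $\theta$
countable in $V[G]$ is tight. In that case Sealing holds in every extension
in which $\theta$ is countable.

\begin{theorem}
\label{main}
Suppose there is a proper class of Woodin cardinals and $\kappa$ is faithful.
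\begin{enumerate}
\item Every extension in which $(2^\kappa)^V$ is countable is good. So
$\Col(\omega,2^\kappa)$ forces {\rm(S1)}.
\item Some cardinal $\theta$ seals. So $\Col(\omega,\theta)$ forces Sealing.
\end{enumerate}
\end{theorem}

Before the proof we draw the consequences promised in \S1.

\begin{corollary}
\label{below}
If $\nu$ is faithful and $V_\nu$ has a faithful cardinal, then some
$\theta<\nu$ seals.
\end{corollary}

\begin{proof}
Theorem \ref{main} applies in $V_\nu$, so some $\theta<\nu$ seals there. Let
$V[G]\subseteq V[G']$ be given, with $\theta$ countable in $V[G]$. Let $j$
witness the faithfulness of $\nu$ for a closure point above both posets, and
let $R=j(V_\nu)$. Then $\theta$ seals in $R$, so $R[G]\subseteq R[G']$ is
tight. This pair has the same uB sets, canonical extensions and sharps as the
given one.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item Suppose there are proper classes of Woodin cardinals and of strong
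cardinals, and $\kappa$ is strong reflecting strongs. Then both conclusions
of Theorem \ref{main} hold. If $\kappa$ is not the least such cardinal, then
some $\theta<\kappa$ seals, and so $\Col(\omega,2^{2^\kappa})$ forces
Sealing.
\item If $\delta$ is a Woodin limit of Woodin cardinals, then for some
$\theta<\delta$, $\Col(\omega,\theta)$ forces Sealing over $V_\delta$. No
large cardinals above $\delta$ are needed.
\item If there is a proper class of Woodin cardinals and $\kappa$ is
supercompact, then some $\theta<\kappa$ seals.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from parts (1) and (3) of Lemma \ref{examples}, Theorem
\ref{main} and Corollary \ref{below}. For (2), apply (1) in $V_\delta$. In
(3), $\kappa$ is faithful and is a Woodin limit of Woodin cardinals. So
$V_\kappa$ has a faithful cardinal, and Corollary \ref{below} applies.
\end{proof}

The proof of Theorem \ref{main} goes as follows. Faithfulness puts the uB
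sets of many extensions $V[G]$ into a single derived model $D$, that of $M$
at $j(\kappa)$. Once $V_{\kappa+1}$ is countable, the countable hulls of
$j(V_\kappa)$ look like the models $R_N$ of \S4. So by Theorem
\ref{invariance} they compute truth in $D$ correctly. In \S6 we deduce that
the uB sets of $V[G]$ are closed under definability in $D$. In \S7 we cut $D$
at the least ordinal which is definable from these sets and bounds their
Wadge ranks. The model $L(\Gamma^{V[G]})$ embeds into the part of $D$ below
the cut. As $V[G]$ grows the cut can only move down, so eventually it stops
moving.

\section{The hulls}

In this section and the next, $\kappa$ is faithful, $\lambda>\kappa$ is a
closure point, and $j:V\to M$ is a background witnessing faithfulness for
$\lambda$. Let $R=j(V_\kappa)$ and $T=j(t)$. An extension is {\em small\/} if
it is by a poset in $V_\lambda$. If $V[G]$ is small, then $V[G]$ and $R[G]$
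agree below rank $\lambda$ and have the same parameters. Canonical extensions
from one small extension to another are also the same on both sides, since
they are given by codes of rank $<\lambda$.

Call $X\subseteq R$ {\em $j$-closed\/} if it contains $(V_{\kappa+1})^V$ as a
subset, is closed under pairing, and is closed under $j(f)$ for each
$f:V_\kappa\to V_\kappa$ in $V$. Such an $X$ is an elementary substructure of
$(R,\in,T)$.

\begin{lemma}
\label{condense}
The following holds in every small extension $V[G]$. Let $X$ be $j$-closed,
with uncollapse $\sigma:(\bar R,\bar T)\to(R,T)$, and let $h$ be generic over
$\bar R$ for a poset in $\bar R$. Let $\mu_1,\ldots,\mu_n$ be codes over
$\bar R[h]$ for $\bar A_1,\ldots,\bar A_n$, and suppose that
$\sigma\mu_1,\ldots,\sigma\mu_n$ are codes over $R[G]$ for $A_1,\ldots,A_n$.
Then for all reals $\vec x$ of $\bar R[h]$,
$$\bar T[h](\bar A_1,\ldots,\bar A_n,\vec x)=T[G](A_1,\ldots,A_n,\vec x).$$
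\end{lemma}

\begin{proof}
Suppose some condition forces the contrary. Choose $\eta$ and
$\bar\pi:\bar N\to V_\eta$ as in \S4, with $\lambda$ and the extender of $j$
in the range of $\bar\pi$. Then $j(V_\eta)=M\cap V_\eta$ is the ultrapower of
$V_\eta$ by that extender. Let $\bar\jmath:\bar N\to\bar M$ be the
corresponding ultrapower of $\bar N$. Then
$$p'=(\bar M,\bar\jmath,j,\bar\pi\re\bar M)$$
is a position.

By elementarity there is $G\in V$, generic over $\bar N$, such that the lemma
fails in $\bar N[G]$ for $\bar\jmath$. Let $X$, $\sigma$, $h$, the $\mu$'s
and $\vec x$ be a counterexample there. Let $\hat\sigma:Q\to\bar M$ be the
uncollapse of
$$\{\bar\jmath(f)(a)\mid f\in\bar N,\ \mathrm{dom}(f)=V^{\bar N}_{\bar\kappa},\
a\in X\}\prec\bar M.$$
As $X$ is $\bar\jmath$-closed, this hull meets $R_{\bar M}$ exactly in $X$.
So $\hat\sigma$ extends $\sigma$, and is the identity on
$V^{\bar N}_{\bar\kappa+1}$. It follows that
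$$p=(Q,\hat\sigma^{-1}\circ\bar\jmath,j,\bar\pi\circ\hat\sigma)$$
is a position, with $R_Q=\bar R$ and $t_Q=\bar T$.

Consider the stages $(p,h)$ and $(p',G)$. For $1\leq r\leq n$, the first
sends $\bar A_r$ to $S(\bar\pi\sigma\mu_r)$, and the second sends $A_r$ to
the same set. By Theorem \ref{invariance} the two types are equal, a
contradiction.
\end{proof}

\begin{lemma}
\label{three}
Let $V[G]$ be a small extension in which $(2^\kappa)^V$ is countable. Let
$\vec a$ be parameters of $V[G]$ and let $\varphi$ be a formula.
\begin{enumerate}
\item If $T[G](\vec a)$ contains the formula ``there is a real $x$ such that
$\varphi$'', then $\varphi\in T[G](\vec a,x)$ for some real $x\in V[G]$.
\item The set $C=\{x\in\R^{V[G]}\mid\varphi\in T[G](\vec a,x)\}$ is uB in
$V[G]$.
\item Suppose $V[G']\supseteq V[G]$ is small and
$\varphi\in T[G'](\vec a,B')$ for some $B'\in\Gamma^{V[G']}$. Then
$\varphi\in T[G](\vec a,B)$ for some $B\in\Gamma^{V[G]}$.
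\end{enumerate}
\end{lemma}

\begin{proof}
Work in $V[G]$. By a {\em hull\/} we mean an elementary
$\sigma:\bar V\to V_\zeta[G]$, with $\bar V$ a countable model and $\zeta$
large, whose range contains $j\re V_{\kappa+1}$, $G$, and the finitely many
other objects under discussion. Bars denote preimages. As $(V_{\kappa+1})^V$
is countable, it is a subset of $\ran(\sigma)$. Hence $\ran(\sigma)\cap R$ is
$j$-closed, and its collapse is $(\bar R,\bar T)$.

Suppose a poset $\mathbb{Q}\in R[G]$ is given. Choose codes over $R[G]$ for
the sets in $\vec a$, so complete that they remain codes after forcing with
$\mathbb{Q}$. Take a hull with $\mathbb{Q}$ and these codes in its range. For
each of these codes $\mu$, the pointwise image of $\bar\mu$ is $\mu$. If
$h\subseteq\bar{\mathbb{Q}}$ is generic over $\bar V$ and lies in $V[G]$,
then $\bar G*h$ is generic over $\bar R$, and Lemma \ref{condense} gives
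$$\bar T[\bar G*h](\sigma^{-1}(\vec a),x)=T[G](\vec a,x)\qquad
\mbox{for all reals }x\in\bar R[\bar G*h].\eqno(\dagger)$$

(1) Each real of a derived model appears at a bounded stage. So there are
$\mathbb{Q}\in R[G]$ and $q\in\mathbb{Q}$ forcing that
$\varphi\in T[G*\dot H](\vec a,x)$ for some real $x$ of $R[G*\dot H]$. Take a
hull and an $h$ with $\bar q\in h$. By elementarity there is a real
$x\in\bar R[\bar G*h]$ such that $\varphi$ belongs to the left side of
$(\dagger)$. This $x$ is in $V[G]$.

(2) Choose a cardinal $\gamma<\lambda$ such that all $\gamma$-uB sets of
$V[G]$ are uB, and let $\mathbb{Q}=\Col(\omega,\gamma)$. Every real of
$V[G*H]$ is then in $R[G*H]$. Let $\dot C$ be a name for
$\{x\mid\varphi\in T[G*\dot H](\vec a,x)\}$. By $(\dagger)$,
$\sigma^{-1}(\dot C)^h=C\cap\bar V[h]$ for all hulls and all $h$. Now apply
Fact B.

(3) Write $V[G']=V[G*H]$ with $H\subseteq\mathbb{Q}\in V_\lambda[G]$. Choose
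a Woodin $\delta$ above the rank of the two step iteration, and an
inaccessible $\gamma$ with $\delta<\gamma<\lambda$ such that all $\gamma$-uB
sets of $V[G]$ are uB. As $\lambda$ is a closure point, $B'$ has a
$\gamma$-complete code whose measures lie in some $V_\beta$, $\beta<\lambda$.
By faithfulness it is a code over $R[G*H]$. So some $q\in H$ forces that
there is a $\gamma$-complete code $\nu$ over $R[G*\dot H]$, with measures in
$V_\beta$, such that $\varphi\in T[G*\dot H](\vec a,S(\nu))$.

Take a hull and an $h$ with $\bar q\in h$, and let $\nu$ be the code over
$\bar R[\bar G*h]$ given by elementarity. Then $\sigma\nu$ is a
$\gamma$-complete system in $V[G]$, with measures in $V_\beta$. By the choice
of $\gamma$, the set $B=S(\sigma\nu)$ is uB in $V[G]$, and hence in $R[G]$.
As $\sigma\nu$ has rank $<\lambda$, it belongs to $R[G]$ and is a code for
$B$ over that model. Lemma \ref{condense} gives $\varphi\in T[G](\vec a,B)$.
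\end{proof}

\section{The cut}

Fix a small extension $V[G_\infty]$ and a generic
$K\subseteq\Col(\omega,{<}j(\kappa))$ over it. Let $D=L(\Hom^*)$ be the
resulting derived model of $M[G_\infty]$ at $j(\kappa)$. In the next three
lemmas, $V[G]$ and $V[G']$ range over the small extensions contained in
$V[G_\infty]$ in which $(2^\kappa)^V$ is countable. By Fact D(2),
$$T[G](\vec a)=\Th(\Hom^*;\vec a^{\,*})$$
for all parameters $\vec a$ of $V[G]$. So Lemma \ref{three} is a statement
about truth in $D$.

Let $w$ be the Wadge rank function of $D$, where a set and its complement
have the same rank. Thus $w(B)\leq w(A)$ iff $B$ or its complement is a
continuous preimage of $A$.

\begin{definition}
\rm ${\cal H}_G$ is the class of elements of $D$ that are definable in $D$ from
$\Hom^*$, indiscernibles, and finitely many $a^*$ with $a$ a parameter of
$V[G]$. The {\em cut\/} $\xi_G$ is the least ordinal in ${\cal H}_G$ which is
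larger than $w(A^*)$ for all $A\in\Gamma^{V[G]}$. Let
$$\Delta_G=\{B\in D\mid B\subseteq\R^*\mbox{ and }w(B)<\xi_G\}.$$
\end{definition}

The cut exists because $\Theta^D\in{\cal H}_G$. Note that ${\cal H}_G$ is
closed under definability in $D$, so $\Delta_G\in{\cal H}_G$.

\begin{lemma}
\label{trace}
\begin{enumerate}
\item Every nonempty set of reals in ${\cal H}_G$ has a member in $V[G]$. In
particular the reals in ${\cal H}_G$ are those of $V[G]$.
\item The sets of reals in ${\cal H}_G$ are exactly the $A^*$ with
$A\in\Gamma^{V[G]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{three}(1). For (2), let $C\in{\cal H}_G$ be a set of
reals. By Lemma \ref{three}(2), $A=C\cap V[G]$ is uB in $V[G]$. The symmetric
difference of $C$ and $A^*$ is in ${\cal H}_G$ and has no member in $V[G]$.
By (1) it is empty.
\end{proof}

\begin{lemma}
\label{embed}
$V[G]$ is good, and $\Th(\Gamma^{V[G]};\vec a)=\Th(\Delta_G;\vec a^{\,*})$
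for all its parameters $\vec a$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_G$. We first show that
${\cal H}_G\cap L(\Delta)\prec L(\Delta)$. Let $Z$ be a nonempty class
definable in $L(\Delta)$ from elements of ${\cal H}_G$. We must find a member
of $Z$ in ${\cal H}_G$.

Any finitely many members of $\Delta$ are definable from a real and one of
them of largest rank. So every element of $L(\Delta)$ is ordinal definable
there from $\Delta$, a single $B\in\Delta$, and a real. Let $\cal B$ be the
set of those $B\in\Delta$ that serve in this way for some member of $Z$. Then
$\cal B$ is nonempty, closed under complements, and in ${\cal H}_G$.

The least rank of a member of $\cal B$ is an ordinal in ${\cal H}_G$ below
$\xi_G$. By the minimality of $\xi_G$, it is at most $w(A^*)$ for some
$A\in\Gamma^{V[G]}$. So some real codes a continuous $f$ with
$f^{-1}[A^*]\in\cal B$. By Lemma \ref{trace}(1) there is such a real in
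$V[G]$, which gives us some $B\in{\cal B}\cap{\cal H}_G$. By the same lemma
there is a real $x\in V[G]$ such that some member of $Z$ is ordinal definable
in $L(\Delta)$ from $\Delta$, $B$ and $x$. The least such member, in the
canonical wellorder, is in ${\cal H}_G$.

By Lemma \ref{trace}, the transitive collapse of ${\cal H}_G\cap L(\Delta)$
sends each $A^*$ to $A$ and sends $\Delta$ to $\Gamma^{V[G]}$. The hull
contains a proper class of ordinals, so its collapse is $L(\Gamma^{V[G]})$.
By Lemma \ref{trace}(2), every set of reals in the collapse is in
$\Gamma^{V[G]}$. The collapse satisfies $\AD^+$, because $L(\Delta)$ is an
inner model of $D$ with the same reals. Thus $V[G]$ is good.

Finally, the hull contains all the indiscernibles of $D$, so the collapse
fixes all large enough cardinals. These are indiscernibles for both
$L(\Gamma^{V[G]})$ and $L(\Delta)$, and the two theories agree.
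\end{proof}

\begin{lemma}
\label{down}
If $V[G]\subseteq V[G']$, then $\xi_{G'}\leq\xi_G$. If equality holds, then
the pair is tight.
\end{lemma}

\begin{proof}
A set and its canonical extension have the same $A^*$. So
${\cal H}_G\subseteq{\cal H}_{G'}$, and in particular
$\xi_G\in{\cal H}_{G'}$. Suppose that $w(B'^*)\geq\xi_G$ for some
$B'\in\Gamma^{V[G']}$. This is expressed by a formula in $T[G'](\vec a,B')$,
where $\vec a$ are the parameters of $V[G]$ used to define $\xi_G$. By Lemma
\ref{three}(3) there is $B\in\Gamma^{V[G]}$ with $w(B^*)\geq\xi_G$, which is
absurd. Hence $\xi_{G'}\leq\xi_G$.

If the cuts are equal, then $\Delta_G=\Delta_{G'}$, and the pair is tight by
Lemma \ref{embed}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
Any given extension is small for a suitable choice of $\lambda$ and $j$. So
part (1) follows from Lemma \ref{embed}.

Suppose that no cardinal seals. We claim that for each infinite $\theta$,
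$\Col(\omega,\theta)$ forces that there is a two step iteration producing a
pair which is not tight. Indeed, there is such a pair $V[G]\subseteq V[G']$
with $(2^\theta)^V$ countable in $V[G]$. Then $V[G]$ contains a generic for
$\Col(\omega,\theta)$, and the claim follows by homogeneity.

Let $\theta_0=2^\kappa$. Given $\theta_n$, choose $\theta_{n+1}>\theta_n$ so
that $\Col(\omega,\theta_n)$ forces that there is such an iteration of size
$<\theta_{n+1}$. Let $\theta_\omega=2^{\sup_n\theta_n}$. Choose a closure
point $\lambda>\theta_\omega$, an embedding $j$ for $\lambda$, and a generic
$G_\infty\subseteq\Col(\omega,\theta_\omega)$. Inside $V[G_\infty]$ build
small extensions
$$V[g_0]\subseteq V[G_0]\subseteq V[G'_0]\subseteq V[g_1]\subseteq
V[G_1]\subseteq V[G'_1]\subseteq\cdots$$
such that $g_n$ is generic for $\Col(\omega,\theta_n)$ and the pair
$V[G_n]\subseteq V[G'_n]$ is not tight. This is possible because
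$\Col(\omega,\theta_{n+1})$ absorbs the forcing leading to $V[G'_n]$, and
because at each step the dense sets to be met are countable in number in
$V[G_\infty]$.

By Lemma \ref{down}, $\xi_{G_{n+1}}\leq\xi_{G'_n}<\xi_{G_n}$ for all $n$.
This infinite descending sequence of ordinals is a contradiction, and part
(2) is proved.
\hfill$\blacklozenge$

\end{document}
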